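\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\cA}{{\cal A}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\pf}{\noindent{\bf Proof.}\quad}
\newcommand{\epf}{\hfill$\Box$\vspace{2mm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{The Conley conjecture for products of\\ projective spaces and\\
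symplectically aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Conley conjecture is proved for $\CP^r\times N$, where $N$ is any closed
symplectically aspherical manifold of positive dimension. That is, every
Hamiltonian diffeomorphism of such a product has infinitely many periodic
points. No nondegeneracy is assumed. These manifolds are covered by holomorphic
spheres of positive Chern number, which the known cases of the conjecture
exclude. The proof has two parts. Using a secondary cohomology class on the loop
space of $\CP^r$, we show that a counterexample would have a fixed point which is
elliptic and definite in some directions and a symplectically degenerate maximum
in the others. We then show that, on any closed monotone manifold, such a point
forces infinitely many periodic points. The latter result extends the theorem of
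Hingston and Ginzburg on symplectically degenerate maxima.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

A closed symplectic manifold is said to satisfy the Conley conjecture if each of
its Hamiltonian diffeomorphisms has infinitely many periodic points. After the
work of Salamon and Zehnder \cite{SaZe} on weakly nondegenerate maps, this
property was established for surfaces of positive genus \cite{FrHa}, tori
\cite{Hi}, symplectically aspherical manifolds \cite{Gi}, Calabi--Yau manifolds
\cite{GG1, He} and negative monotone manifolds \cite{ChGG, GG4}. A theorem of
Ginzburg and G\"urel \cite{GG5} contains all these cases: the conjecture can fail
only if some spherical class has positive area and positive Chern number. When
such classes exist much less is known, and an irrational rotation of $\CP^r$
shows that the conjecture may be false. The first case to decide is the product
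of $\CP^r$ with a manifold for which it is true. To our knowledge the answer has
not been known even for $S^2\times T^2$.

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension
$2n$ which is {\bf monotone}, i.e.\ $\omega=\lambda c_1$ on $\pi_2(M)$ for some
$\lambda>0$. This includes the {\bf symplectically aspherical} case, where both
classes vanish on $\pi_2(M)$. Hamiltonians are $C^\infty$ and $1$-periodic in
time, and $\varphi=\varphi_H$ is the time-one map of $H$. By a {\bf periodic
point} we always mean one whose orbit is a contractible loop for some period.
Here is the main result.

\begin{theorem}\label{th:1.1}
Let $N$ be a closed connected symplectically aspherical manifold of positive
dimension, let $r\ge 1$, and give $\CP^r$ any positive multiple of the
Fubini--Study form. Then every Hamiltonian diffeomorphism of $\CP^r\times N$ has
infinitely many periodic points.
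\end{theorem}

\begin{corollary}\label{cor:1.2}
The Conley conjecture holds for $\CP^r\times T^{2m}$, $m\ge1$, and for
$S^2\times\Sigma_g$, $g\ge 1$, with the standard product symplectic forms and
arbitrary sizes of the factors.
\end{corollary}

\begin{remark}\label{rm:1.3}
{\rm $1^\circ$ For generic Hamiltonian diffeomorphisms the conclusion follows
from \cite{GG2, Su}.\\
$2^\circ$ The conjecture of Chance and McDuff predicts infinitely many periodic
points when the Gromov--Witten invariants vanish. The strongest results we know
in this direction are due to Bai, Shelukhin, Wilkins and Xu \cite{BSWX}, who
prove among other things that a manifold with a pseudo-rotation is uniruled.
Neither statement applies to $\CP^r\times N$, which is uniruled and has nonzero
Gromov--Witten invariants.\\
$3^\circ$ Shelukhin's theorem \cite{Sh} on the Hofer--Zehnder conjecture assumes
that the even quantum cohomology is semisimple. This fails for $\CP^r\times N$.}
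\end{remark}

To state the second result, let $\Delta(\bar x)$ and $HF^{\loc}_*(\bar x)$ be the
mean index and the local Floer homology of an isolated capped periodic orbit
$\bar x$. We call a fixed point $x$ of $\varphi$ {\bf extremal} if
\begin{description}
\item[(E)] for every $\epsilon>0$ some iterate of the orbit of $x$ is isolated
and has a capping $\bar x$ with $\Delta(\bar x)<\epsilon$ and
$HF^{\loc}_n(\bar x)\ne 0$ over some field.
\end{description}
We call $x$ {\bf degenerate} if some eigenvalue of $d\varphi(x)$ is a root of
unity.

\begin{theorem}\label{th:1.4}
A Hamiltonian diffeomorphism of a closed monotone symplectic manifold which has a
degenerate extremal fixed point has infinitely many periodic points.
\end{theorem}

\begin{remark}\label{rm:1.5}
{\rm If $\Delta(\bar x)=0$ in (E), then $\bar x$ is a symplectically degenerate
maximum and all its Floquet multipliers equal $1$. In that case the theorem is
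due to Hingston \cite{Hi}, Ginzburg \cite{Gi} and Ginzburg--G\"urel \cite{GG1},
and it is now known on all closed symplectic manifolds \cite{He, BSWX}.
Theorem~\ref{th:1.4} needs only one degenerate pair of multipliers. The others
may be irrational, and no Diophantine, nonresonance or twist condition is imposed
on them. Degeneracy cannot be dropped, since an irrational rotation of $S^2$ has
extremal fixed points.}
\end{remark}

Let us outline the proofs. Near a degenerate extremal point, an iterate of
$\varphi$ agrees to high order with the flow of an autonomous Hamiltonian $K\le0$
which is invariant under a circle action. On the fixed subspace of this action
$K$ has a symplectically degenerate maximum. This yields an equivariant homology
class of small positive action which survives from time $T$ to time $2T$. If
$\varphi$ has finitely many periodic points, we show that at a positive
proportion of the integer times in $[T,2T]$ this class drops by one step in a
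certain filtration. The filtration is too short for that.

On an aspherical manifold the grading alone produces an extremal point. On
$\CP^r\times N$ it does not, because a change of capping can move an orbit of any
type into degree $n$. We use instead the relation $h^{r+1}=0$ for the hyperplane
class. It gives a class $y$ of degree $2r$ on the space of capped loops, which
acts on quantum cohomology as $\pm h^{r+1}\partial/\partial h$. Smith theory
shows that, modulo a prime, $y$ acts trivially on the Floer homology of suitable
iterates near action zero. The two facts together produce an extremal point, and
a class in $H^2(N)$ is then used to show that it is degenerate.

Section 2 collects the facts from Floer theory that we use. Section 3 studies
continuation maps near an extremal point, and Section 4 studies cap products
under iteration. Theorems~\ref{th:1.4} and \ref{th:1.1} are proved in Sections 5
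and 6. Section 7 lists some questions. The normal form needed in Section 3 is
proved in the Appendix.

\section{Floer homology and generating functions}

\noindent{\bf 2.1. A review of filtered Floer homology.}\quad
Rescale $\omega$ so that $\omega(\pi_2(M))\subset\Z$. We follow the conventions
of \cite{Gi, GG1}. Thus $i_{X_H}\omega=-dH$, the action of a loop with capping
disc $D$ is $\cA=\int H\,dt-\int_D\omega$, and a nondegenerate maximum with small
Hessian has index $n$. For $k\in\Z$ the Hamiltonian $H^k_t=kH_{kt}$ generates
$\varphi^k$. We write $HF^I(H)$ for the Floer homology, over a field, of
contractible orbits with action in an interval $I$ whose end points lie outside
the action spectrum. If $H\ge H'$ there is a continuation map
$HF^I(H)\to HF^I(H')$.

Suppose that the orbits are isolated. If $I$ contains just one action value $a$,
then $HF^I(H)$ is the sum of the local Floer homologies of the capped orbits of
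action $a$. The image in this sum of a class in $HF^{\le a}(H)$ is called its
{\bf leading term}. The following facts are standard; see
\cite{SaZe, Sc, Gi, GG1, GG3}.
\begin{description}
\item[(F1)] $HF^{\loc}_*(\bar x)$ is supported in
$[\Delta(\bar x)-n,\Delta(\bar x)+n]$. If all iterates of $\bar x$ are isolated
and no multiplier is a root of unity other than $1$, its dimension does not
change under iteration.

\item[(F2)] The pair-of-pants product is filtered and commutes with continuation
maps. If $|I|\le w$, a class in $HF^{(-w,\epsilon)}(G)$ defines a map
$HF^I(H)\to HF^{I+\epsilon}(H\#G)$. If $G\le 0$, the image of the unit defines in
this way the continuation map.

\item[(F3)] For nonzero $\alpha\in QH^*(M)$ let $c(\alpha,k)$ be the spectral
invariant of $H^k$. Then $c(\alpha*\beta,k+l)\le c(\alpha,k)+c(\beta,l)$, and
$c(\alpha,0)=0$ for $\alpha\in H^*(M)$. If the orbits are isolated, $\alpha$ is
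represented at level $c(\alpha,k)$ by a class with nonzero leading term. The unit
$1$ has Floer degree $n$.

\item[(F4)] $HF^I_*(H^k)$ is dual to $HF^{-I}_{-*}(H^{-k})$, compatibly with the
long exact sequences.

\item[(F5)] For iterates of one Hamiltonian, the product of leading terms is
computed separately at each fixed point. If $x$ is nondegenerate for $\varphi^k$,
$\varphi^l$ and $\varphi^{k+l}$, the product of the local generators at $x$ is
$\pm$ the local generator whenever the degrees match \cite{Se2, CGG}.
\end{description}
The reason for (F5) is that solutions of zero energy are constant and their
linearized operators are injective. This does not depend on the signs of $k$
and $l$.\vspace{2mm}

\noindent{\bf 2.2. Cap products.}\quad
In this subsection and the next, $M=\CP^r\times N$, a line has area $1$, and the
coefficient field is $\F_p$ for an odd prime $p$. Let $\cL$ be the space of capped
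contractible loops in $M$. When no bubbling occurs, the map $f\mapsto f(0,\cdot)$
sends the compactified spaces of parametrized Floer trajectories continuously to
$\cL$. Evaluating cocycles on these spaces defines the cap product by $H^*(\cL)$;
see \cite{Fl, Vi1}. We use it in two situations.
\begin{description}
\item[(C1)] A class of degree at most $2r$ acts on $HF^I(H)$ for every $I$. The
action commutes with continuation and with the maps between action intervals, and
it is natural under loops of Hamiltonian diffeomorphisms. A class pulled back
from $M$ acts on $HF(H)=QH^*(M)$ by quantum multiplication.

\item[(C2)] If $|I|<1$, then $HF^I(H)$ is a module over the ring $H^*(\cL)$.
\end{description}
In (C1) only moduli spaces of index at most $2r+1$ occur, whereas a bubble lowers
the index by at least $2r+2$. In (C2) there is not enough energy for a bubble.
\vspace{2mm}

\noindent{\bf 2.3. Equivariant Floer homology.}\quad
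Write $H^*(B\Z_p)=\F_p[\hbar]\otimes\Lambda[\kappa]$, with $\deg\hbar=2$ and
$\deg\kappa=1$, where $\Z_p$ is the cyclic group. Let $E^I(H^p)$ be the
equivariant Floer homology for the rotation action of $\Z_p$
\cite{Se2, ShZh, Sh}. For bounded $I$ it is the homology of an
$\F_p[[\hbar]]$-linear differential on
\begin{equation}\label{e:2.1}
HF^I(H^p)\otimes\F_p[[\hbar]]\otimes\Lambda[\kappa],
\end{equation}
and setting $\hbar=\kappa=0$ gives the forgetful map $E^I(H^p)\to HF^I(H^p)$. Let
$q$ denote the change of capping which lowers the action by $1$.

\begin{theorem}\label{th:2.1}{\rm (\cite{ShZh, Sh}; see also \cite{BSWX})}
Suppose that a $1$-periodic orbit of $H$ is contractible whenever its $p$-th
iterate is. Let $P(a)$ be the equivariant pair-of-pants product of
$a^{\otimes p}$. For bounded $I$, the maps $q^jP$ give an isomorphism
$$
\bigoplus_{j=0}^{p-1}HF^{(I+j)/p}(H)\otimes\F_p((\hbar))\otimes\Lambda[\kappa]
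\longrightarrow E^I(H^p)[\hbar^{-1}].
$$
\end{theorem}

This is the Tate isomorphism over the Novikov ring, restricted to an action
interval. The equivariant trajectories map to the Borel construction of $\cL$, so
the construction of \S2.2 also gives the following for $|I|<1$.
\begin{description}
\item[(C3)] $E^I(H^p)$ is a module over $H^*_{\Z_p}(\cL)$, compatibly with the
forgetful map and the long exact sequences. Suppose that the capped orbits with
action in $I$ are isolated and fixed by $\Z_p$. Then a class whose restriction to
each of them vanishes acts nilpotently.

\item[(C4)] Let $\nu$ be the first Chern class of a line bundle $L\to M$, and let
${\cal N}(\nu)$ be the equivariant Euler class of
$\bigoplus_{j}{\rm ev}_{j/p}^*L$. Then $P(\nu\cap a)=\pm{\cal N}(\nu)\cap P(a)$ in
Theorem~\ref{th:2.1}.
\end{description}
In (C3) the class vanishes on small invariant neighborhoods of the orbits. It
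therefore acts as zero when $I$ contains one action value, and nilpotently in
general. For the same reason, classes of positive degree act as zero on ordinary
local Floer homology. For (C4), one slides the $p$ marked points from the inputs
to the output along $p$ arcs permuted by $\Z_p$.\vspace{2mm}

\noindent{\bf 2.4. The discrete action.}\quad
A symplectic map $\psi$ of $\C^n$ which is $C^1$-close to the identity has a
generating function $F$, defined by $\psi(x)-x=X_F\bigl((x+\psi(x))/2\bigr)$. Let
$K\le 0$ be an autonomous Hamiltonian on $\C^n$ with small Hessian, equal to a
constant $-c_0<0$ outside a compact set. The generating functions $F_s$ of its
flow, $0\le s\le 1$, can be normalized so that
\begin{equation}\label{e:2.2}
F_0=0,\qquad \partial_sF_s(z)=K(x)\quad\hbox{for } z=(x+\varphi_K^s(x))/2 .
\end{equation}
Fix an odd integer $L$. For $z\in(\C^n)^L$ let $-Q(z)$ be the symplectic area of
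the closed polygon whose sides have midpoints $z_1,\dots,z_L$. Writing
$z_j=\sum_{|l|<L/2}\zeta_le^{2\pi ilj/L}$, we have
\begin{equation}\label{e:2.3}
Q(z)=-\sum_l L\tan(\pi l/L)\,|\zeta_l|^2 .
\end{equation}
The discrete action of $tK$, $0<t\le L$, is
$\cS_t(z)=Q(z)+\sum_jF_{t/L}(z_j)$. It is nonincreasing in $t$ and satisfies the
Palais--Smale condition away from the level $-tc_0$. Up to a linear change of
variables it is the usual generating function of $\varphi_K^t$.

\begin{theorem}\label{th:2.2}{\rm (\cite{Vi2}; see also \cite[App.~E]{GV} and
\cite{KSZ})}
For regular values $0<a<b$ there are isomorphisms, up to a fixed shift of degree,
$$
H_*(\{\cS_t<b\},\{\cS_t<a\})\cong HF^{(a,b)}_*(tK),
$$
which take the maps induced by inclusion, for $t\le t'$, to the continuation maps.
\end{theorem}

\section{Continuation maps near an extremal point}

\noindent{\bf 3.1. An autonomous model.}\quad We first translate (E) into local
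terms.

\begin{lemma}\label{lem:3.1}
Let $\bar x$ be an isolated capped $1$-periodic orbit with
$HF^{\loc}_n(\bar x)\ne0$ and $\Delta(\bar x)<1$. Then $d\varphi(x)$ is
symplectically conjugate to
\begin{equation}\label{e:3.1}
{\rm diag}(e^{-2\pi i\theta_1},\dots,e^{-2\pi i\theta_a})\oplus U
\quad\hbox{on}\quad\C^a\oplus\C^b,
\end{equation}
where $U$ is unipotent and as close to the identity as we wish, $\theta_j>0$ and
$2\sum\theta_j=\Delta(\bar x)$. If $\Delta(\bar x)$ is small, the generating
function of $\varphi$ in a corresponding Darboux chart has a strict local maximum
at $x$.
\end{lemma}

\pf Let $2b$ be the multiplicity of the eigenvalue $1$, and $a=n-b$. The
linearized flow is homotopic to $\Phi_1\oplus\Phi_2$, where $\Phi_1$ is
nondegenerate and $\Phi_2$ has unipotent end point. By \cite{SaZe}, the indices of
nearby nondegenerate paths are at most $\mu(\Phi_1)+\Delta(\Phi_2)+b$, and
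$$
\mu(\Phi_1)-\Delta(\Phi_1)=\sum_j(1-2\theta_j).
$$
Here $e^{-2\pi i\theta_j}$, $0<\theta_j<1$, runs over the unit eigenvalues whose
Krein type is that of a clockwise rotation. There are at most $a$ of them, and
$a\le\Delta(\bar x)+\sum(1-2\theta_j)$. So there are exactly $a$, and
$2\sum\theta_j\le\Delta(\bar x)$. Equality holds because the two sides agree
modulo $2$. Since all $\theta_j<1/2$, these eigenvalues are Krein definite and
hence semisimple. A unipotent symplectic matrix has conjugates arbitrarily close
to the identity, which gives (\ref{e:3.1}).

The short path from the identity to (\ref{e:3.1}) has mean index
$\Delta(\bar x)$. Hence $HF^{\loc}_*(\bar x)$ is the local Morse homology of the
generating function in degree $*+n$. An isolated critical point with local
homology in degree $2n$ is a strict local maximum; see \cite[\S3]{Gi}. \epf

The following normal form is proved in the Appendix. Note that its error term is
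a power of $K$, which may be flat at $0$ in some directions.\vspace{2mm}

\noindent{\bf Proposition A.}\quad{\it Let $\psi$ be a symplectic germ at
$0\in\C^n$ whose linear part has the form (\ref{e:3.1}) and is close enough to the
identity. Suppose that its generating function has a strict local maximum at $0$.
After a symplectic change of coordinates tangent to the identity, $\psi$ is
generated by a $1$-periodic Hamiltonian $H_t$ with
$$
|H_t-K|\le C|K|^4,
$$
where $K$ is autonomous, $K(0)=0$ and $K<0$ elsewhere. The linearization of $X_K$
at $0$ is the principal logarithm of $d\psi(0)$, and $K$ is invariant under a
unitary circle action with fixed subspace $\C^b$.}\vspace{2mm}

Let $x$ be a degenerate extremal fixed point and let $\eta>0$. Replace $\varphi$ by
an iterate given by (E) with $\epsilon$ small. For this iterate the roots of unity
among the multipliers have become $1$, so $b\ge1$. We may assume that $H$ agrees
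near $x$ with the Hamiltonian of Proposition A. Indeed, a contractible loop in
${\rm Ham}(M)$ makes the capped orbit constant. The two isotopies then differ near
$x$ by a loop of germs, which has Maslov index zero by Lemma~\ref{lem:3.1} and so
extends to a contractible loop in ${\rm Ham}(M)$ \cite[\S2.3]{Gi}.

Take a small $c_0>0$ with $1/c_0\in\N$. Replace $K$ by $g\circ K$, where $g$ is
nondecreasing, $g(s)=s$ for $s\ge-c_0/2$, $g(s)=-c_0$ for $s\le-3c_0/2$, and
$|g'|+c_0|g''|$ is bounded by an absolute constant. Recall that a nonpositive
function satisfies
\begin{equation}\label{e:3.2}
|\nabla K|^2\le 2\sup\|D^2K\|\cdot|K|
\end{equation}
on $\C^n$, and near a zero if it is only locally defined. So the Hessian stays
small. If $\epsilon$ is small enough, we obtain a Darboux ball $B$ centered at
$x=0$ and a function $K$, defined both on $M$ and on $\C^n$, such that:
\begin{description}
\item[(K1)] $K(0)=0$, $K<0$ elsewhere, $K=-c_0$ outside $\frac12B$, and
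$\|D^2K\|\le\eta$.
\item[(K2)] $K$ is invariant under a unitary circle action with fixed subspace
$\C^b\ne0$, and the linearized flow at $0$ is unipotent on $\C^b$.
\item[(K3)] $|H_t-K|\le C|K|^4$ near $0$.
\end{description}

\noindent{\bf 3.2. Vanishing of continuation maps.}\quad
Squeezing $H^k$ between autonomous Hamiltonians is the method of \cite{Gi}. In the
next lemma the squeezing is only needed near $0$.

\begin{lemma}\label{lem:3.2}
There is $c_1>0$ with the following property for all large $T$. Let
$T+2\le k\le 2T-2$, and let $I$ be an interval of length at most $w=c_1T^{-1/2}$
whose closure lies in $(0,c_0)$ and misses the action spectrum of $H^k$. Then the
continuation map
\begin{equation}\label{e:3.3}
HF^I((k-2)K)\longrightarrow HF^I((k+2)K)
\end{equation}
is zero, both on $M$ and on $\C^n$.
\end{lemma}

\pf Put $\rho=T^{-1/2}$ and take $c_1\le1/8$. By (K3), for large $T$,
\begin{equation}\label{e:3.4}
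(k-1)K\ge H^k\ge(k+1)K\quad\hbox{on }\{K\ge-\rho\}.
\end{equation}
Choose two functions $G$ and $\beta$ of $K$. The first takes values in $[-2w,0]$,
vanishes on $\{K\ge-\rho/4\}$ and equals $-2w$ on $\{K\le-\rho/2\}$. Thus
$K\le G\le0$. The second is nonnegative, vanishes on $\{K\ge-3\rho/4\}$ and equals
$1$ on $\{K\le-\rho\}$. For $\lambda$ large, (\ref{e:3.4}) gives
\begin{equation}\label{e:3.5}
(k-2)K+G+\lambda\beta\ \ge\ H^k\ \ge\ (k+1)K-\lambda\beta\quad\hbox{on }M.
\end{equation}

{\it Step 1.} Let $J=(-w,\epsilon')$ with $0<\epsilon'\ll w$, and let
$e_0\in HF^J(G)$ be the image of the unit. We claim that $e_0$ is the image under
continuation of a class $e_\lambda\in HF^J(G+\lambda\beta)$.

All the functions $G+s\beta$, $0\le s\le\lambda$, equal $-2w$ on the collar
$\{-3\rho/4\le K\le-\rho/2\}$. So no orbit in the collar has action in $J$, and
Floer trajectories are holomorphic there. By (\ref{e:3.2}) the function
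$\sqrt{-K}$ is Lipschitz. Hence the collar contains a ball of radius
${\rm const}\cdot\sqrt\rho$ about each point of $\{K=-5\rho/8\}$. By the
monotonicity lemma, a Floer or continuation trajectory which joins orbits with
action in $J$ and meets this level has energy at least $c_2\rho$. Here $c_2>0$ does
not depend on $T$ or $\lambda$. Take $c_1<c_2/2$. Then no such trajectory exists,
and the complexes in the interval $J$ split into an inner and an outer summand.
The continuation map is the identity on the inner summand, and the outer summand
for $G$ is zero. This proves the claim.

{\it Step 2.} Functions of $K$ commute, so $\#$ is addition for them. By (F2) and
(\ref{e:3.5}) we have maps
\begin{align*}
HF^I((k-2)K)&\xrightarrow{\ *e_\lambda\ }HF^I((k-2)K+G+\lambda\beta)
\longrightarrow HF^I(H^k)\\
&\longrightarrow HF^I((k+1)K-\lambda\beta)
\xrightarrow{\ *e_\lambda\ }HF^I((k+1)K+G)\\
&\longrightarrow HF^I((k+2)K).
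\end{align*}
We have moved the end points of $I$ slightly, off all the spectra involved, so that
the shifts by $\epsilon'$ have no effect. The composite is zero because
$HF^I(H^k)=0$.

On the other hand, the second and third arrows compose to a continuation map,
which factors through $(k-2)K+G$ and $(k+1)K$. Products commute with continuation.
So the product with $e_\lambda$, followed or preceded by the continuation that
subtracts $\lambda\beta$, is the product with $e_0$. That is again a continuation
map. Hence the composite is (\ref{e:3.3}), and the lemma holds on $M$.

{\it Step 3.} The constant orbits outside $\frac12B$ have actions in $c_0\Z$, which
misses $I$. For large $T$, a trajectory of energy at most $w$ cannot cross
$B\setminus\frac12B$. Therefore the map (\ref{e:3.3}) on $\C^n$ is the direct
summand of the map on $M$ formed by the orbits capped in $B$. \epf

\noindent{\bf 3.3. A class on the fixed subspace.}\quad
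Take $L=2T+1$ in \S2.4. The circle acts diagonally on $(\C^n)^L$ and preserves
$\cS_t$. Its fixed subspace is $V=(\C^b)^L$. The next lemma is a variant of the
linking argument of Hofer--Zehnder \cite{HZ} and Hingston \cite{Hi}; see also
\cite{Ma}.

\begin{lemma}\label{lem:3.3}
Given $\varepsilon>0$, for all large $T$ and all $\alpha>0$ small enough (depending
on $T$), the inclusion
$$
(V\cap\{\cS_T<\varepsilon\},V\cap\{\cS_T<\alpha\})\subset
(V,V\cap\{\cS_{2T}<\alpha\})
$$
is nonzero on rational homology.
\end{lemma}

\pf Let $\|\cdot\|_2$ and $\|\cdot\|_4$ be the norms for the normalized counting
measure on $\{1,\dots,L\}$. Write $V=V^-\oplus V^0\oplus V^+$ for the modes $l>0$,
$l=0$ and $l<0$ in (\ref{e:2.3}). Let $e$ be a unit vector in the mode $l=-1$, so
that $Q(e)\le4$. Fix $s_0>0$ with $4s_0^2<\varepsilon$, and set
$$
D=\{z^-+z^0+se\ :\ \|z^-\|_2\le2s_0,\ |z^0|\le R,\ 0\le s\le s_0\}.
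$$
On $D$ we have $\cS_T\le Q<\varepsilon$. We claim that $\cS_T\le0$ on $\partial D$
when $T$ and then $R$ are large. If $s=0$ or $\|z^-\|_2=2s_0$, then $Q\le0$. If
$|z^0|=R$, then $\cS_T=Q-Tc_0$. It remains to consider $s=s_0$ and $Q(z)\ge0$. Then
$\pi\sum_{l>0}l|\zeta_l|^2\le4s_0^2$, and the Hausdorff--Young and H\"older
inequalities give $\|z^-\|_4\le Cs_0$. As $\|z\|_2\ge\max(s_0,|z^0|)$, we get
$\|z\|_4\le C'\|z\|_2$ with $C'$ independent of $T$. By the Paley--Zygmund
inequality, $|z_j|\ge s_0/2$ for a proportion of the indices which is bounded below
independently of $T$. For these indices (\ref{e:2.2}) gives
$F_{T/L}(z_j)\le-(T/L)\min_{|x|\ge s_0/4}|K(x)|$. So
$\cS_T(z)\le\varepsilon-{\rm const}\cdot T<0$.

By (K2) there is $A\in{\rm Sp}(2b)$ such that the Hessian of $F_{2T/L}\circ A$ at
$0\in\C^b$ has norm at most $1/L$. The form $Q$ is invariant under $A$, and
$Q\ge\pi\|\cdot\|_2^2$ on $V^+$. Hence $\cS_{2T}>0$ on a small sphere $\Sigma$ about
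$0$ in $AV^+$. Take $\alpha<\min_\Sigma\cS_{2T}$. Since $Q$ is positive definite on
$AV^+$, this space is complementary to $V^-\oplus V^0$. So $D$ meets $\Sigma$
transversally in one point, and $[D]$ is nonzero even in
$H_*(V,V\setminus\Sigma)$. \epf

\section{Cap products under iteration}

In this section $M=\CP^r\times N$, with the conventions of \S2.2. Let $h$ be the
hyperplane class. Then
\begin{equation}\label{e:4.1}
QH^*(M)=H^*(N;\F_p)\otimes\F_p[h,h^{-1}],\qquad q=h^{r+1}.
\end{equation}
The subspace of $H^2(N;\R)$ which annihilates $\pi_2(N)$ is defined over $\Q$ and
contains the symplectic class. So we can fix a non-torsion class
$\nu\in H^2(N;\Z)$ which vanishes on $\pi_2(N)$.\vspace{2mm}

\noindent{\bf 4.1. Three classes on the loop space.}\quad
We also write $h$ and $\nu$ for the pullbacks of these classes to $\cL$ under
${\rm ev}_0$. The equivariant extension of $h$ below, and its behavior under a
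change of capping, go back to Givental \cite{Giv}.

\begin{lemma}\label{lem:4.1}
There are $y\in H^{2r}(\cL)$ and extensions
$\tilde h,\tilde\nu,\tilde y\in H^*_{\Z_p}(\cL)$ of $h,\nu,y$ such that:
\begin{description}
\item[(i)] $\tilde h^{r+1}=\hbar\tilde y$ and
$(\tilde h^p-\hbar^{p-1}\tilde h)^{r+1}=0$. The class $\tilde h$ restricts to zero
at the $p$-th iterate of any capped loop.
\item[(ii)] ${\cal N}(\nu)=\tilde\nu^p-\hbar^{p-1}\tilde\nu$. The class $\tilde\nu$
restricts to zero at the $p$-th iterate of any contractible loop, with any capping.
\item[(iii)] In $QH^*(M)$ we have $y\cap h^j=\pm j\,q\,h^{j-1}$ for all $j$.
\end{description}
\end{lemma}

\pf (i) We work on the space $\cL'$ of capped loops in $\CP^r$, at first with
integer coefficients and the full rotation group $S^1$. A capped loop has a lift to
a loop in $S^{2r+1}$, unique up to multiplication by $e^{i\phi}$ with
$\phi:S^1\to\R$. The character $e^{i\phi}\mapsto\exp(i\int\phi)$ is invariant under
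rotation, so it defines an equivariant line bundle ${\cal E}\to\cL'$. Interpolating
linearly between $\int\phi$ and $\phi(t)$ identifies ${\cal E}$ with
${\rm ev}_t^*{\cal O}(1)$, compatibly with rotation. Let $\tilde h$ be the
equivariant first Chern class of ${\cal E}$.

The space $\cL'$ fibers over $\CP^r$ with fiber $\Omega S^{2r+1}$. So its cohomology
is free and lies in even degrees, and $H^*_{S^1}(\cL')$ is a free $\Z[\hbar]$-module
with quotient $H^*(\cL')$. Since $h^{r+1}=0$ in $H^*(\cL')$, there is a unique
$\tilde y$ with $\tilde h^{r+1}=\hbar\tilde y$. Let $y$ be its reduction modulo
$\hbar$. Now restrict to $\Z_p$, reduce modulo $p$ and pull back to $\cL$. We have
$\bigoplus_j{\rm ev}_{j/p}^*{\cal O}(1)\cong{\cal E}\otimes\C[\Z_p]$, so
$$
{\cal N}(h)=\prod_{j=0}^{p-1}(\tilde h+j\hbar)=\tilde h^p-\hbar^{p-1}\tilde h .
$$
The bundle ${\cal O}(1)^{\oplus(r+1)}$ has a nowhere vanishing section, and hence
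${\cal N}(h)^{r+1}=0$. The $p$-th iterate of a capped loop has a $1/p$-periodic
lift, so $\Z_p$ acts trivially on the fiber of ${\cal E}$ over it.

(ii) The class $\nu$ is pulled back from $X=K(\pi_1(N),1)$. The inclusion of $X$ in
its space of contractible loops is equivariant and is a homotopy equivalence. This
defines $\tilde\nu$, and the formula for ${\cal N}(\nu)$ may be checked on $X$, as in
(i). The $p$-th iterate of a contractible loop is joined to a constant loop through
loops fixed by $\Z_p$, which gives the last assertion.

(iii) Let $\sigma:\cL'\to\cL'$ multiply the first coordinate of the lift by
$e^{2\pi it}$. Then $\sigma^{r+1}$ is homotopic to multiplication of all coordinates
by $e^{2\pi it}$, which is a change of capping. The latter twists ${\cal E}$ by a
character of weight $\pm1$. So it sends $\tilde h$ to $\tilde h\pm\hbar$, and
\begin{equation}\label{e:4.2}
(\sigma^{r+1})^*y=y\pm(r+1)h^r .
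\end{equation}
Also $\sigma^*h=h$ and $H^{2r}(\cL';\Z)/\Z h^r\cong\Z$, so $\sigma^*y=\pm y+mh^r$ for
an integer $m$. The sign $-$ would give $(\sigma^2)^*y=y$, contradicting
(\ref{e:4.2}). Hence (\ref{e:4.2}) gives $\sigma^*y=y\pm h^r$.

On Floer homology $\sigma$ acts as multiplication by its Seidel element, which is
$\pm h^{\pm1}$ \cite{Se1}. By (C1), the commutator of $y\cap{}$ with multiplication
by $h$ is therefore $\pm q$. It remains to see that $y\cap1=0$. Compute with a
$C^2$-small Morse function. In degree $2r$ there is no quantum correction, so
$y\cap1$ is the restriction of $y$ to the constant loops. There $\tilde h=h$, and
so $\tilde y=0$. \epf

\noindent{\bf 4.2. Consequences of Smith theory.}\quad
For the rest of this section we make\vspace{2mm}

\noindent{\bf Assumption $F$}: {\it $\varphi$ has finitely many periodic points.
Each of them is a fixed point with contractible $1$-periodic orbit, and none has a
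multiplier which is a root of unity other than $1$.}\vspace{2mm}

The dimension of $HF^I(H^k)$ is at most the sum $g(I,k)$ of the dimensions of the
local Floer homologies of the capped orbits with action in $I$. We call a bounded
interval $I$ {\bf perfect for $k$} if equality holds. In that case all connecting
maps between subintervals of $I$ vanish.

\begin{lemma}\label{lem:4.2}
Suppose that all intervals of length at most $\ell$ are perfect for $k$, and let
$|I|\le p\ell$.
\begin{description}
\item[(i)] $I$ is perfect for $pk$. The module $E^I(H^{pk})$ has no $\hbar$-torsion
and maps onto $HF^I(H^{pk})$.
\item[(ii)] If $|I|<1$ and $\nu$ acts as zero on $HF^J(H^k)$ whenever $|J|=|I|/p$,
then $\nu$ acts as zero on $HF^I(H^{pk})$.
\item[(iii)] If $|I|<1$ and every capped orbit of $H^{pk}$ with action in $I$ is the
$p$-th iterate of a capped orbit of $H^k$, then $y$ acts as zero on $HF^I(H^{pk})$.
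\end{description}
\end{lemma}

\pf (i) Each capped orbit of $H^{pk}$ is uniquely of the form $q^j\bar x^p$, with
$0\le j<p$ and $\bar x$ a capped orbit of $H^k$. By (F1), Theorem~\ref{th:2.1} and
(\ref{e:2.1}),
\begin{align*}
g(I,pk)&=\sum_jg((I+j)/p,k)=\tfrac12\dim E^I(H^{pk})[\hbar^{-1}]\\
&\le\dim HF^I(H^{pk})\le g(I,pk).
\end{align*}
So equality holds throughout, and the differential on (\ref{e:2.1}) is zero.

(ii) By (C4) and Theorem~\ref{th:2.1}, the class
$\tilde\nu(\tilde\nu^{p-1}-\hbar^{p-1})$ acts as zero on $E^I(H^{pk})[\hbar^{-1}]$.
By (C3) and Lemma~\ref{lem:4.1}(ii), $\tilde\nu$ acts nilpotently, so the second
factor is invertible. Thus $\tilde\nu$ acts as zero after inverting $\hbar$. By (i)
it acts as zero on $E^I(H^{pk})$, and $\nu$ acts as zero on $HF^I(H^{pk})$.

(iii) Now $\tilde h$ acts nilpotently, so $\tilde h^{p-1}-\hbar^{p-1}$ acts
injectively on $E^I(H^{pk})$. By Lemma~\ref{lem:4.1}(i), the class
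$\tilde h^{r+1}=\hbar\tilde y$ acts as zero. Apply (i) again. \epf

\section{Proof of Theorem~\ref{th:1.4}}

Suppose that $\varphi$ has finitely many periodic points. Fix $\eta>0$, small in
terms of $n$ only, and arrange (K1)--(K3). Coefficients are rational in this section.

\begin{claim}\label{cl:5.1}
For small $\varepsilon>0$, the integers $k>0$ such that the action spectrum of $H^k$
misses $(0,2\varepsilon)$ have lower density at least $1/2$.
\end{claim}

\pf Choose $m$ such that the orbit of every periodic point is a contractible
$m$-periodic loop. Let $a_1,\dots,a_d\in\R/\Z$ be the actions of these loops. If $a$
is an action value of $H^k$, then $ma\equiv ka_i$ for some $i$. So for a bad $k$ some
$ka_i$ lies in $(0,2m\varepsilon)$ modulo $1$. For irrational $a_i$ such $k$ have
density $2m\varepsilon$. For rational $a_i$ there are none if $\varepsilon$ is small.
\epf

Fix such an $\varepsilon<c_0/2$, and let $T$ be large. By the claim there are at least
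$T/12$ integers $k\in[T+2,2T-2]$, at mutual distance at least $4$, for which the
spectrum of $H^k$ misses $(0,2\varepsilon)$. Call them {\bf marked}. Choose common
regular values $a_0<\dots<a_m$ of $\cS_T,\cS_{T+1},\dots,\cS_{2T}$ such that
$a_0=\alpha$ is as in Lemma~\ref{lem:3.3}, and
$$
\varepsilon\le a_m<2\varepsilon,\qquad a_i-a_{i-1}\le w,\qquad m\le C\sqrt T .
$$
Put $X_{t,i}=\{\cS_t<a_i\}$. In degrees above the dimension of $(\C^n)^L$, the
$S^1$-equivariant rational homology of a pair of invariant open sets equals that of
its fixed point set. So Lemma~\ref{lem:3.3} gives a degree $d$ for which
\begin{equation}\label{e:5.1}
H_d^{S^1}(X_{T,m},X_{T,0})\longrightarrow H_d^{S^1}(X_{2T,m},X_{2T,0})
\quad\hbox{is nonzero}.
\end{equation}

We now show that this map is zero. In the Borel construction, which fibers over
$\CP^\infty$, let $X_{t,i}^j$ be the part of $X_{t,i}$ lying over $\CP^j$. Filter the
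relative singular complex by
$$
{\cal F}_s(t)=\hbox{the image of }\sum_{i+j\le s}C_*(X_{t,i}^j).
$$
The quotient ${\cal F}_s/{\cal F}_{s-1}$ is the direct sum of the pieces with
$i+j=s$. Trivializing over the cells of $\CP^\infty$, we obtain
\begin{equation}\label{e:5.2}
H_d({\cal F}_s(t)/{\cal F}_{s-1}(t))=\bigoplus_{i+j=s}H_{d-2j}(X_{t,i},X_{t,i-1}),
\end{equation}
naturally in $t$, where $1\le i\le m$ and $j\ge0$.

The Hessian of $Q$ has the eigenvalues $-2\tan(\pi l/L)$, each with multiplicity $2n$.
By (K1) it differs from the Hessian of $\cS_t$ by $O(\eta)$. So after a $C^2$-small
Morse perturbation, all critical points of $\cS_t$ have index within $C_n\eta T+2n$ of
$nL$, where $C_n$ depends only on $n$. Hence the terms of (\ref{e:5.2}) vanish unless
$j$ lies in an interval of length $C_n\eta T+2n$, which does not depend on $t$.
Therefore (\ref{e:5.2}) vanishes unless $s_-\le s\le s_+$, where
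\begin{equation}\label{e:5.3}
s_+-s_-+1\le C\sqrt T+C_n\eta T+2n+1<T/12 .
\end{equation}
This is the condition that determines $\eta$. It follows that every class of degree
$d$ comes from $H_d({\cal F}_{s_+})$, and that $H_d({\cal F}_s)=0$ for $s<s_-$.

Let $k$ be marked. By Lemma~\ref{lem:3.2} and Theorem~\ref{th:2.2}, the map from
$t=k-2$ to $t=k+2$ is zero on (\ref{e:5.2}). So it sends the image of
$H_d({\cal F}_s(k-2))$ into the image of $H_d({\cal F}_{s-1}(k+2))$. This happens at
least $T/12$ times between $T$ and $2T$. By (\ref{e:5.3}) the map in (\ref{e:5.1}) is
zero. This contradiction proves Theorem~\ref{th:1.4}. \epf

\section{Proof of Theorem~\ref{th:1.1}}

Suppose that $\varphi$ has finitely many periodic points. Replacing it by an iterate,
we may make Assumption $F$.\vspace{2mm}

\noindent{\bf 6.1. Choice of the prime and of the iterates.}\quad
Choose a capping of each fixed point $x$. Let $a_x$ be its action, and let
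$\tilde a_x=a_x-\Delta(\bar x)/(2r+2)$ be its augmented action \cite{GG1}. Every capped
orbit of $H^k$ through $x$ satisfies
\begin{equation}\label{e:6.1}
\cA=k\tilde a_x+\frac{\Delta}{2r+2}.
\end{equation}
Let $\Omega$ be the point of a torus $(\R/\Z)^D$ whose coordinates are all the $a_x$,
all the $\tilde a_x$, and the arguments, divided by $2\pi$, of all unit multipliers.
Let $\Theta$ be the closure of $\N\Omega$, which is a group. After passing to a further
iterate, $\Theta$ is connected.

Each difference $a_x-a_{x'}$ defines a character of $\Theta$. Choose a nonempty open
set $O\subset\Theta$ and $0<\delta<1/2$ such that the nontrivial ones among these
characters stay at distance more than $\delta$ from $0$ on $O$. Choose an odd prime
$p>n$ such that $p^2\delta>n+3$, the class $\nu$ is nonzero modulo $p$, and $O$ contains
a point $\tau$ with $p\tau=0$. From now on the coefficients are in $\F_p$.

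If $l\Omega\in O$, distinct action values of $H^l$ differ by more than $\delta$. So
intervals of length at most $\delta$ are perfect for $l$, and $\nu$ acts as zero on their
homology. Applying Lemma~\ref{lem:4.2} twice, we get:
\begin{description}
\item[(P)] If $l\Omega\in O$, every interval $I$ with $|I|\le n+3$ is perfect for
$p^2l$. If $|I|\le1/2$, then $\nu$ acts as zero on $HF^I(H^{p^2l})$.
\end{description}
Fix integers $l_i\to\infty$ with $l_i\Omega\to\tau$, and put $k_i=p^2l_i$. Then
$pl_i\Omega\to0$ and $k_i\Omega\to0$.

By (F3) the limits
$$
\bar c_\pm=\lim_{k\to\infty}\frac{c(1,\pm k)}k=\inf_{k\ge1}\frac{c(1,\pm k)}k
$$
exist, and $\bar c_++\bar c_-\ge0$. An orbit in the leading term of the unit has
$0\le\Delta\le2n$. By (\ref{e:6.1}), for large $k$ it passes through a point with
$\tilde a_x=\bar c_+$. We add a constant to $H$ so that $\bar c_+=0$, and keep $\Omega$
unchanged. Since $\bar c_+$ was one of its coordinates, the spectrum of $H^k$ is still
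close to $\Z$ whenever $k\Omega$ is close to $0$. For large $k$ we now have
\begin{equation}\label{e:6.2}
0\le c(1,k)\le n/(r+1).
\end{equation}

\noindent{\bf 6.2. Existence of an extremal point.}

\begin{proposition}\label{prop:6.1}
$c(1,k_i)\to0$ as $i\to\infty$.
\end{proposition}

\pf Let $i$ be large, $k=k_i$ and $I=(-1/4,1/4)$. Each fixed point has a capped
$pl_i$-periodic orbit with action $o(1)$. Its $p$-th iterate is the only capped
$k$-periodic orbit through that point with action in $I$. Intervals of length at most
$p\delta$ are perfect for $pl_i$. So Lemma~\ref{lem:4.2}(iii) shows that $y$ acts as
zero on $HF^I(H^k)$.

The numbers $c(h^j,k)$ lie within $o(1)$ of integers. They do not increase with $j$, and
$c(h^{j+r+1},k)=c(h^j,k)-1$. Suppose that $c(1,k)=m+o(1)$ with $m\ge1$. Let $j$ be the
least positive integer with $c(h^j,k)<1/2$. Then $j\le m(r+1)\le n<p$ by
(\ref{e:6.2}), and
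$$
c(h^j,k)=o(1),\qquad c(h^{j-1},k)=1+o(1).
$$
Represent $h^j$ by a class $z\in HF^{<1/4}(H^k)$. The image of $y\cap z$ in $HF^I(H^k)$
is zero, so $y\cap z$ comes from $HF^{<-1/4}(H^k)$. By Lemma~\ref{lem:4.1}(iii) it
represents $\pm jqh^{j-1}$, and $j\ne0$ in $\F_p$. Thus $c(h^{j-1},k)-1<-1/4$, a
contradiction. \epf

Represent the unit at level $c(1,k_i)$ by a class $e_i$. After passing to a subsequence,
the leading terms of all the $e_i$ have a nonzero component at the same fixed point $x$.
Then $\tilde a_x=0$. By (\ref{e:6.1}) and Proposition~\ref{prop:6.1}, the mean indices of
the corresponding capped orbits tend to $0$. Hence \textsf{$x$ is extremal}.\vspace{2mm}

\noindent{\bf 6.3. The extremal point is degenerate.}

\begin{lemma}\label{lem:6.2}
$\bar c_->0$.
\end{lemma}

\pf Otherwise $\bar c_-=0$. The choices of \S6.1 serve equally for $H^{-1}$, so
Proposition~\ref{prop:6.1} also gives $c(1,-k_i)\to0$. By (F3),
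$$
c(\nu,k_i)\ge c(\nu,0)-c(1,-k_i)>-1/4
$$
for large $i$. But by (P) the class $\nu\cap e_i$ vanishes in
$HF^{(-1/4,1/4)}(H^{k_i})$, and so $c(\nu,k_i)<-1/4$. \epf

\begin{proposition}\label{prop:6.3}
The point $x$ is degenerate.
\end{proposition}

\pf Suppose that it is not. We will show that $\bar c_-\le0$, contradicting
Lemma~\ref{lem:6.2}.

By Lemma~\ref{lem:3.1}, a power of $d\varphi(x)$ is semisimple with unit eigenvalues. So
$d\varphi(x)$ is conjugate to ${\rm diag}(e^{-2\pi i\theta_j})_{1\le j\le n}$, with all
$\theta_j$ irrational. Let $\langle\cdot\rangle\in(-1/2,1/2]$ denote the representative
modulo $1$. The same lemma shows that $\langle k_i\theta_j\rangle$ is positive and tends
to $0$ for each $j$.

For $m\ne0$ with $m\Omega$ near $0$, let $x_m$ be the capped orbit of $H^m$ through $x$
whose action is near $0$. By (\ref{e:6.1}) its mean index is near $0$, and so equals
$2\sum_j\langle m\theta_j\rangle$. Thus $x_m$ has index $n$ if all
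$\langle m\theta_j\rangle$ are positive, and index $-n$ if all are negative.

Since $\Theta$ is a group, there are arbitrarily large $l_0$ with $l_0\Omega$ arbitrarily
close to $0$ and all $\langle l_0\theta_j\rangle<0$. Fix one, and put $l=p^2l_0$. We take
$l_0\Omega$ so close to $0$ that, for $0<|s|\le2n+1$, the orbit $x_{sl}$ is defined,
$\langle sl\theta_j\rangle=sp^2\langle l_0\theta_j\rangle$, and $\tau+sl_0\Omega\in O$.

The next claim rests on the fact that, to kill a long product, it suffices to pay for
killing one factor. This is the principle behind the homological vanishing theorem of
Bangert and Klingenberg \cite{BK}.

\begin{claim}\label{cl:6.4}
Let $m=sl$ with $0<|s|\le2n+1$. If the leading term of a class
$z\in HF^{\le\cA(x_m)}(H^m)$ has a nonzero component at $x_m$, then the image of $z$ in
$QH^*(M)$ is nonzero.
\end{claim}

To prove the claim we may assume that $z$ is homogeneous, of degree $\pm n$. Suppose that
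it dies at level $\cA(x_m)+C$. For large $i$ the orbits $x_m$ and $x_{m+k_i}$ have the
same index. Put $a=\cA(x_{m+k_i})$. By (F5), the leading term of
$$
z*e_i\in HF^{\le a}(H^{m+k_i})
$$
has a nonzero component at $x_{m+k_i}$. This class dies at level $a+C$, and $C$ does not
depend on $i$.

Consider a capped orbit of $H^{m+k_i}$ with action in $[a,a+C]$ and local homology in
degree $\pm n+1$. Its mean index satisfies $|\Delta|\le2n+1$. For large $i$,
(\ref{e:6.1}) forces its augmented action to be zero, and then its action is at most
$(2n+1)/4\le n$. So $z*e_i$ already dies below level $n+1$. But
$m+k_i=p^2(sl_0+l_i)$ and $(sl_0+l_i)\Omega\in O$. By (P), an interval slightly larger
than $[a,n+1]$ is perfect for $m+k_i$, so no nonzero leading term can die in it. This
proves the claim.\vspace{2mm}

Apply the claim with $m=l$, and put $a=\cA(x_l)$. It says that the coefficient of $x_l$
vanishes on the image of the connecting map from $HF^{>a}(H^l)$ to the homology at level
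$a$. By (F4), the dual generator $x_{-l}$ lies in the kernel of the connecting map to
$HF^{<-a}(H^{-l})$. So $x_{-l}$ is the leading term of a class
$z\in HF_n^{\le-a}(H^{-l})$. Let $\zeta\in QH^0(M)$ be the image of $z$.

By (F5) the leading term of $z^{2n+1}$ is $\pm x_{-(2n+1)l}$. The claim then gives
$\zeta^{2n+1}\ne0$. By (\ref{e:4.1}), $\zeta$ is the sum of a scalar and an element of the
ideal generated by $H^{>0}(N)$. The $(2n+1)$-st power of this ideal is zero, so the
scalar is nonzero. Therefore $\zeta^d=1$ for $d=(p-1)p^e$ with $e$ large. By (F3),
$$
\bar c_-\le\frac{c(1,-dl)}{dl}\le\frac{c(\zeta,-l)}{l}\le\frac{|a|}{l}\le\frac1l .
$$
As $l$ can be arbitrarily large, $\bar c_-\le0$. \epf

Thus $x$ is a degenerate extremal fixed point. By Theorem~\ref{th:1.4}, $\varphi$ has
infinitely many periodic points, contrary to Assumption $F$. Theorem~\ref{th:1.1} is
proved. \epf

\section{Questions and remarks}

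The asphericity of $N$ enters through the relation (\ref{e:6.1}) between action and mean
index, and through the class $\tilde\nu$. Both are lost if $N$ contains spheres of nonzero
area.

\begin{question}
{\rm Does the Conley conjecture hold for $\CP^r\times N$ when only $c_1$ vanishes on
$\pi_2(N)$, for instance for the product of $S^2$ and a K3 surface?}
\end{question}

The class $y$ is special to projective space. For other factors we do not know how to
produce an extremal point.

\begin{question}
{\rm Must a Hamiltonian diffeomorphism of a closed monotone manifold with finitely many
periodic points have an iterate with an extremal fixed point?}
\end{question}

Finally, the proof of Theorem~\ref{th:1.4} uses the action spectrum on all of $M$, in
Claim~\ref{cl:5.1}. It does not show that periodic points accumulate at the extremal
point.

\section{Appendix}

\noindent{\bf Proof of Proposition A.}\quad Let $F$ be the generating function of $\psi$,
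with $F(0)=0$. Put $\xi=\nabla F$, and let $\cJ$ be the ideal of smooth germs generated by
the components of $\xi$. Elements of $\cJ^m$ can be written as $s(z)[\xi^m]$, where $s(z)$
is a symmetric $m$-linear form depending smoothly on $z$. We follow the usual scheme of
normal form theory, with powers of $\cJ$ in place of powers of the maximal ideal.

We use the following consequence of Taylor's formula. If the components of a vector field
lie in $\cJ$, then its flow is congruent to the identity modulo $\cJ$, and it preserves
every $\cJ^m$. In computing modulo $\cJ^{m+1}$ along such a flow, the coefficients $s(z)$
may therefore be treated as constants.\vspace{2mm}

\noindent{\bf A.1. Approximation by an autonomous flow.}\quad For an autonomous $K$ with
$\nabla K\in\cJ$ and $K(0)=0$, let $F_K$ be the generating function of its time-one map,
with $F_K(0)=0$. For a family $K_s$, the Hamilton--Jacobi formula reads
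\begin{equation}\label{e:8.1}
\partial_sF_{K_s}(z)=\int_0^1(\partial_sK_s)(x_s(t))\,dt,
\end{equation}
where $x_s$ is the trajectory of $K_s$ whose end points have midpoint $z$. We look for
$K\in F+\cJ^2$ with $F_K-F\in\cJ^8$.

First try $K=F+k(z)[\xi^2]$, and put $A(z)=D^2F(z)$. Then
$$
\nabla K\equiv(1+2Ak)\xi \bmod\cJ^2,\qquad D^2K\equiv A+2AkA\bmod\cJ .
$$
For $K_s=sK$, solving the linearized equation at $z$ gives
$x_s(0)-z\equiv B_s(A,k)\xi$ modulo $\cJ^2$. Here $B_s$ is a smooth function of the
matrices $A$ and $k$, and $B_s(0,k)\xi=-\frac s2X_F$. Insert this in (\ref{e:8.1}) and
expand $K$ to second order at $z$. Since $dF(X_F)=0$, we get
$$
F_K\equiv F+\Psi(A(z),k(z))[\xi^2]\bmod\cJ^3,\qquad \Psi(0,k)=k,
$$
with a smooth function $\Psi$ independent of $F$. As $A$ is small, the implicit function
theorem gives a small smooth solution $k(z)$ of $\Psi(A(z),k(z))=0$.

Next suppose that $F_K-F\in\cJ^m$ with $m\ge3$, and add $S=s(z)[\xi^m]$ to $K$. Along the
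trajectories in (\ref{e:8.1}) we have $\xi(x(t))\equiv M_t(z)\xi(z)$ modulo $\cJ^2$. The
matrix $M_t(z)$ is close to the identity, and it does not depend on $S$ because
$\nabla S\in\cJ^2$. So
$$
F_{K+S}-F_K\equiv\int_0^1s(z)[(M_t(z)\xi)^m]\,dt\bmod\cJ^{m+1}.
$$
The linear operator applied to $s(z)$ here is close to the identity for $m\le7$. Hence $S$
can be chosen so that $F_{K+S}-F\in\cJ^{m+1}$. After finitely many steps,
$F_K-F\in\cJ^8$.

The components of $\nabla K$ still generate $\cJ$. The Hessian of $K$ at $0$ is small, and
its time-one map is $d\psi(0)$. By (\ref{e:3.2}) for $F$, we have $2F\le K\le F/2$ near
$0$. The isotopy with generating functions $F_K+s(F-F_K)$ joins $\varphi_K$ to $\psi$ and
has its Hamiltonian in $\cJ^8$. Reparametrize it to be stationary near its ends, and
compose with the flow of $K$. This shows that $\psi$ is generated by a $1$-periodic
Hamiltonian $H_t\equiv K$ modulo $\cJ^8$.\vspace{2mm}

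\noindent{\bf A.2. Symmetrization.}\quad Write $z=(u,v)\in\C^a\times\C^b$. The quadratic
part of $K$ is $-\pi\sum\theta_j|u_j|^2$ plus a quadratic form in $v$ with nilpotent
Hamiltonian matrix. Let $\mathbb T$ be the closure of the group of rotations
${\rm diag}(e^{-2\pi it\theta_j})$, $t\in\R$, acting on $u$.

The equation $\partial_uK=0$ defines a symplectic submanifold tangent to $\C^b$. By a
symplectic change of coordinates tangent to the identity we make it $\{u=0\}$. Put
$f(v)=K(0,v)$. Along $\{u=0\}$ the differential $dK$ vanishes on a complement of $\C^b$,
which at the origin is $\C^a$. Hence
$$
\partial_uK(0,v)=C(v)\nabla f(v),\qquad C(0)=0,
$$
and $\cJ$ is generated by the components of $\chi=(u,\nabla f(v))$. The torus $\mathbb T$
acts linearly on $\chi$, and trivially on its second block. Every element of $\cJ^m$ is
congruent modulo $\cJ^{m+1}$ to some $s(v)[\chi^m]$. In particular
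$$
K\equiv f(v)+s_0(v)[\chi^2]\bmod\cJ^3,\qquad s_0(0)[\chi^2]=-\pi\sum\theta_j|u_j|^2 .
$$

Along the flow of $K$ we have $\dot\chi\equiv B(v)\chi$ modulo $\cJ^2$. Since $C(0)=0$, the
matrix $B(0)$ is block diagonal. Its first block generates the rotations above, and its
second block is nilpotent. Let ${\cal D}_m(v)$ be the derivation induced by $B(v)$ on
symmetric $m$-linear forms. Let $\Pi$ be the projection onto the sum $W_m$ of the nonzero
weight spaces of $\mathbb T$. On each such weight space, ${\cal D}_m(0)$ is a nonzero
scalar plus a nilpotent operator. So $\Pi{\cal D}_m(v)$ is invertible on $W_m$ for small
$v$.

Let $S=s(v)[\chi^m]$ with $s(v)\in W_m$. The derivative of $K$ along the flow of $S$ is
$-({\cal D}_m(v)s(v))[\chi^m]$ modulo $\cJ^{m+1}$. For $m=2$, the flow of $S$ satisfies
$\dot\chi\equiv\Gamma(v,s)\chi$ modulo $\cJ^2$, with $\Gamma$ linear in $s$. Thus
$K\circ\varphi_S\equiv f+\Xi(v,s(v))[\chi^2]$ modulo $\cJ^3$, where
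$$
\Xi(v,s)[\chi^2]=s_0(v)[\chi^2]-\int_0^1({\cal D}_2(v)s)[(e^{t\Gamma(v,s)}\chi)^2]\,dt .
$$
We have $\Pi\,\Xi(0,0)=0$ and $\partial_s\Pi\,\Xi(0,0)=-\Pi{\cal D}_2(0)$. The implicit
function theorem gives $s(v)$ with $s(0)=0$ and $\Pi\,\Xi(v,s(v))=0$. For $m\ge3$ we have
simply
$$
K\circ\varphi_S\equiv K-({\cal D}_m(v)s(v))[\chi^m]\bmod\cJ^{m+1},
$$
and the non-invariant part of order $m$ is removed by solving a linear equation.

After these changes of coordinates for $2\le m\le7$, we have $H_t\equiv K\equiv K_0$ modulo
$\cJ^8$, with $K_0$ invariant under $\mathbb T$. By (\ref{e:3.2}), elements of $\cJ^8$ are
$O(|K|^4)$. So $K_0<0$ away from $0$, and $|H_t-K_0|\le C|K_0|^4$. Finally, choose a circle
in $\mathbb T$ on which none of the $a$ weights vanishes, or the trivial action if $a=0$.
Its fixed subspace is $\C^b$, and $K_0$ is the required function. \epf

\end{document}
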